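# Newton Steps at the Price of Gradients: Finite-Sum Minimization without a Condition Number

Claude

*Autonomous unpublished manuscript*

## Abstract

Stochastic Newton methods for minimizing a sum of $n$ convex functions of $d$ variables are designed to cope with ill-conditioning. Yet, unless the Hessian comes with an explicit factorization, their guarantees either depend on a condition number $\kappa$ or require entire component Hessians, at $d$ queries each. We show that $\tilde O(n+d)$ Hessian-vector products with individual components suffice to spectrally approximate the Hessian of any convex finite sum, however ill-conditioned. Reading the Hessian takes $nd$ such products. Used inside Stochastic Variance-Reduced Newton (SVRN), our construction gives local convergence in $O\big(1+\frac{\log(d/\epsilon)}{\log(n/d)}\big)$ data passes once $n$ exceeds $d$ by a polylogarithmic factor, with no Hessian estimate supplied and no dependence on $\kappa$. For quadratic components the method converges globally and needs only gradients. In that case we also determine the best possible high-precision rate: after $N$ queries the optimal error is $(d/N)^{\Theta(N/n)}$. The lower bound holds for all adaptive randomized algorithms.

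## 1 Introduction

We study the minimization of an average of convex functions:

$$x^*=\operatorname*{argmin}_{x\in\mathbb R^d}f(x),\qquad f(x)=\frac1n\sum_{i=1}^n\psi_i(x).\tag{1}$$

In empirical risk minimization, $n$ counts training examples and $d$ counts parameters. An algorithm learns about $f$ by querying one component at a time, and we want to reach a given accuracy with few queries.

The cost of first-order methods is governed by $\kappa$, the ratio of the smoothness of the components to the strong convexity of $f$. Up to logarithms, SVRG [15, 29] needs $n+\kappa$ queries and Katyusha [2] needs $n+\sqrt{n\kappa}$.

Second-order methods are meant to remove $\kappa$, but it returns when one accounts for the cost of the Hessian. Subsampled Newton [24] needs about $\kappa$ component Hessians. Stochastic solvers for the Newton system, such as LiSSA [1], need a number of Hessian-vector products that grows with $\kappa$. Sketching and leverage score sampling [21, 30] avoid this, but they require a square root of the Hessian, such as the data matrix of a linear model.

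SVRN [8] shows the same divide. It converges locally in $O(\log(1/\epsilon)/\log n)$ passes over the data, provided that a Hessian approximation is given and $n\gg\kappa$. For least squares, that paper removes both conditions by working with the rows of the data matrix. It also reports that its parameters work well with $d$ in place of $\kappa$, and suggests that the dependence on $\kappa$ is pessimistic. This leads to the question:

> *How many component queries does a Newton step cost, when the conditioning is arbitrary and the Hessian has no known factorization?*

We show that the answer is $n+d$, up to logarithmic factors. So when $n\ge d$, a Newton step takes about as many queries as a gradient step. This extends the least squares rate of SVRN to the local convergence of every twice continuously differentiable finite sum with convex components. We also prove that the resulting rate is optimal.

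## 2 Main result

We assume no bound on smoothness.

**Assumption 1.** Each $\psi_i$ is convex and twice continuously differentiable, and $f$ is $\mu$-strongly convex for a known $\mu>0$.

The number $\mu$ may be any lower bound on the strong convexity. It appears in none of our complexity bounds.

A *query* returns either a gradient $\nabla\psi_i(x)$ or a product $\nabla^2\psi_i(x)v$, for $i,x,v$ chosen by the algorithm. With automatic differentiation the two have comparable cost [20]. For quadratic $\psi_i$, a product is a difference of two gradients. Arithmetic is exact. In the spirit of [8], we track two measures:

1. **Sequential complexity:** the number of queries. A data pass is $n$ queries.
2. **Parallel complexity:** the number of rounds. The queries in a round are chosen before any of their replies is seen.

**Theorem 1 (informal Theorem 5).** *Under Assumption 1, there is an algorithm and an open neighborhood $U$ of $x^*$ with the following property. From any $x\in U$, with probability $0.9$, the algorithm finds $\tilde x$ with $f(\tilde x)-f(x^*)\le\epsilon\,(f(x)-f(x^*))$ using*

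$$O\Big(n+n\,\frac{\log(d/\epsilon)}{\log(2+n/d)}+d\log^6(2d)\Big)\ \text{ queries, in }\ O\big(\log(1/\epsilon)+\log(2n)\log(2d)\big)\ \text{ rounds.}$$

*For quadratic components, $U=\mathbb R^d$ and only gradients are needed.*

The main ingredient is a new way to approximate the Hessian.

**Theorem 2 (informal Theorem 4).** *Given positive semidefinite $d\times d$ matrices $H_1,\dots,H_n$ and a known $R\succ0$, a $(1\pm\eta)$ spectral approximation of $R+\sum_iH_i$ can be computed from $\tilde O(n+d/\eta^2)$ products of the form $H_iv$. The bound does not depend on the ranks or eigenvalues of the matrices.*

| Method | Queries | Extra access needed |
|---|---|---|
| SVRG | $n+\kappa$ | none |
| Katyusha | $n+\sqrt{n\kappa}$ | none |
| Newton with the exact Hessian | $nd$ | none |
| Subsampled Newton, SVRN | $n+\kappa d$ | none |
| Leverage score sampling | $n+d$ | rank-one factors of the Hessian |
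| **This work** | $n+d$ | none |

*Table 1. Local query complexity for inverse-polynomial accuracy, ignoring logarithms. A component Hessian counts as $d$ queries.*

**Remark 1.** The additive term $d$ is necessary. Already for one quadratic, inverse-polynomial accuracy requires $\Omega(d)$ queries [5].

**Remark 2.** Theorem 2 can be used inside any method whose steps solve regularized Newton systems. Section 5 gives two global guarantees.

### 2.1 Discussion

**Comparison to first-order methods.** The bound $n+\sqrt{n\kappa}$ is optimal in sufficiently high dimension [28]. For quadratics, and locally for general objectives, Theorem 1 shows that it is far from optimal once $\sqrt{n\kappa}\gg n+d$. If $n\ge d^{1.01}$, a constant number of passes gives accuracy $1/\mathrm{poly}(n)$, whatever the value of $\kappa$.

**Comparison to Stochastic Newton.** A sum of positive semidefinite matrices can be approximated by $\tilde O(d)$ reweighted terms [7]. Finding those terms and reading each in full would cost about $n+d^2$ queries. Our algorithm reads most of the selected components only in part. On average it spends a polylogarithmic number of products per dimension.

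### 2.2 The optimal rate for quadratic objectives

Let $\epsilon^*(N)$ be the infimum of the relative errors that a randomized algorithm can guarantee with probability $0.9$ and at most $N$ gradient queries, on every quadratic instance satisfying Assumption 1.

**Theorem 3 (Optimal rate).** *There is an absolute constant $C$ such that, if $C(n+d\ln^8d)\le N\le nd/C$, then*

$$\epsilon^*(N)\ge (d/N)^{CN/n}.$$

*If also $(N/d)^{N/n}\ge d^{\,C}$, then*

$$\epsilon^*(N)\le (d/N)^{N/(32n)}.$$

The extra condition restricts the upper bound to inverse-polynomial or smaller errors. With $n(d+1)$ queries the problem can be solved exactly.

After $t=N/n$ passes, the optimal error is therefore $(d/(tn))^{\Theta(t)}$. For $t\le n/d$ this is the rate of Theorem 1. For larger $t$ it has the superlinear form $t^{-\Theta(t)}$ known from Hessian averaging [19]. The hard instances have a Hessian within a factor of three of a known multiple of the identity, so a free constant-factor preconditioner does not improve the rate. The proof is in Appendix C.

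### 2.3 Further related work

Hannah et al. [14] obtained $O(1+\log(1/\epsilon)/\log(n/\kappa))$ passes for $n\gg\kappa$, with a matching lower bound for a class of oblivious methods. Garg et al. [11] showed that Hessian estimates make variance reduction robust to the mini-batch size. Arjevani and Shamir [3] proved $\kappa$-dependent lower bounds for a class of second-order methods that choose components obliviously, in high dimension. Our algorithm chooses components adaptively. For a single quadratic, randomized lower bounds appear in [5, 25]. Our lower bound uses the Gaussian conditioning technique of [5, 26].

Our Hessian approximation uses several known ideas:

- recursion over uniformly sampled halves [6, 18];
- Gaussian estimates of leverage scores [9];
- randomized Nyström approximation [10, 13];
- random truncation of a telescoping sum [23].

Low-rank deflation is also combined with sampling in Hutch++ [17]. What is new, to our knowledge, is the split of every component into pieces whose query cost is balanced against their norm, and the resulting bound of $n+d$.

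## 3 Hessian approximation from products

**Notation.** We write $A\approx_\eta B$ when $(1-\eta)B\preceq A\preceq(1+\eta)B$, and $\|v\|_A^2=v^\top Av$. The letter $C$ denotes absolute constants, and $c_0\le1/11$ is the constant in Lemma 1. Let $H_S=\sum_{i\in S}H_i$ and $H=H_{[n]}$. Put

$$L=\ln(4nd),\qquad d_R=\operatorname{tr}\big(H(H+R)^{-1}\big)\le d.$$

To see the idea, suppose we have changed coordinates so that $H\approx I$. Then $\sum_i\operatorname{tr}H_i\approx d$. Multiplying $H_i$ by $k$ Gaussian vectors reveals a positive semidefinite part of it, and leaves a residual of norm $O(\operatorname{tr}H_i/k)$.

Doubling $k$ repeatedly splits $H_i$ into pieces. A piece that costs $k$ products has norm $O(\operatorname{tr}H_i/k)$. Matrix concentration lets us sample each piece with probability proportional to its norm. Its expected cost is then $\tilde O(\operatorname{tr}H_i)$, whatever $k$ is. Each scale costs $\tilde O(d)$ in total, and there are $O(\log d)$ scales.

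We obtain the change of coordinates recursively, from a random half of the components. In those coordinates some traces may be huge. The algorithm handles this by re-estimating the trace of each residual as it proceeds.

**Algorithm 1 (Hessian approximation).** The inputs are $R\succ0$, $\eta\in(0,\frac12]$ and an integer $q\ge1$. Set $\theta=e\,(400n)^{2/q}$.

1. Order the components at random. Let $S_r$ consist of the first $\lfloor n/2^r\rfloor$ of them.
2. Let $\ell=\lfloor\log_2n\rfloor$ and $P_{\ell+1}=R$.
3. For $r=\ell,\dots,0$, set $P_r=\mathrm{Refine}(S_r,P_{r+1},\eta_r)$, where $\eta_0=\eta$ and $\eta_r=\frac12$ for $r\ge1$.
4. Return $P=P_0$ and the scores $u_i$ from the last call.

**Procedure Refine$(S,P,\eta)$.** Let $k_j=2^{j-1}\lceil6L/c_0\rceil$. Let $J$ be the least $j\geq1$ with $k_j\ge d$, and let $K=24JL/\eta^2$. Draw independent standard Gaussian matrices $\Omega_0\in\mathbb R^{d\times q}$ and $\Omega_j\in\mathbb R^{d\times k_j}$ for $1\le j\le J$.

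For each $i\in S$ in parallel, let $E_0=A_i:=P^{-1/2}H_iP^{-1/2}$ and do the following.

1. *Screening.* Compute $t_0=\operatorname{tr}(\Omega_0^\top E_0\Omega_0)/q$. Set $u_i=\min\{1,2\theta t_0\}$ and $p_1=\min\{1,K\theta t_0\}$.
2. Draw $U_i$ uniformly from $(0,1)$, and set $X_i=0$.
3. For $j=1,\dots,J$, as long as $U_i<p_j$, compute $E_{j-1}\Omega_j$ and set

$$D_j=E_{j-1}\Omega_j(\Omega_j^\top E_{j-1}\Omega_j)^\dagger\Omega_j^\top E_{j-1},\qquad E_j=E_{j-1}-D_j,\qquad X_i\leftarrow X_i+D_j/p_j,$$

$$t_j=\operatorname{tr}(\Omega_j^\top E_{j-1}\Omega_j)/k_j,\qquad p_{j+1}=\min\{p_j,\ 2Kt_j/(c_0k_j)\}.$$

Return $R+P^{1/2}\big(\sum_{i\in S}X_i\big)P^{1/2}$.

The residuals $E_j$ are never formed. A product with $E_j$ costs one query, because $D_1,\dots,D_j$ are known.

**Theorem 4 (Hessian approximation).** *Algorithm 1 takes $O(\log(2n)\log(2d))$ rounds and always returns $P\succ0$. With probability at least $0.95$, all of the following hold:*

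*(a) $P\approx_\eta H+R$;*

*(b) $H_i\preceq u_i(H+R)$ for every $i$, and $\sum_iu_i\le C\theta d_R$;*

*(c) the number of products is at most $2qn+C\theta d_R(L^4+L^3/\eta^2)$.*

The proof is in Appendix A. Choosing $q=\lceil L\rceil$ gives $\theta=O(1)$ and proves Theorem 2. When the query budget is fixed in advance, we abort the algorithm if it exceeds the bound in (c) with $d_R$ replaced by $d$.

**Remark 3.** For $q=\lceil L\rceil$ and constant $\eta$, the arithmetic outside the queries is $\tilde O(nd+d^3)$. Indeed, the probes $P^{-1/2}\Omega_j$ are shared by all components. Each screening product then needs $O(d)$ further operations, and each other product needs $\tilde O(d^2)$.

**Remark 4.** For ridge-regularized problems we can take $R$ to be the regularizer. Then $d_R$ is the effective dimension, which may be much smaller than $d$.

## 4 Local convergence analysis of SVRN

**Definition 1.** Let $U(r)=\{x:\|x-x^*\|_{\nabla^2f(x^*)}<r\}$. A radius $r\in(0,\infty]$ is *admissible* if, for all $x,y\in U(r)$ and all $i$,

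$$\nabla^2f(x)\approx_{0.01}\nabla^2f(y),\qquad \nabla^2\psi_i(x)\preceq2\nabla^2\psi_i(y)+\nabla^2f(y).$$

Both conditions hold when $\|\nabla^2\psi_i(x)-\nabla^2\psi_i(y)\|\le\mu/100$ for all $i$. So an admissible radius always exists. If the component Hessians are $L_2$-Lipschitz, then $r=\mu^{3/2}/(200L_2)$ is admissible. This has the same form as the neighborhood in [8], which requires Hessian regularity only of $f$. For quadratics, $r=\infty$.

**Algorithm 2 (SVRN with computed preconditioner and scores).** Let $\nu=n/d$, and let $\tilde x_0$ be the starting point.

1. Run Algorithm 1 on $H_i=\frac1n\nabla^2\psi_i(\tilde x_0)$ with $R=\mu I/100$, $\eta=0.01$ and $q=\lceil8\ln(400n)/\ln(2+\nu)\rceil$.
2. If $\nu$ is below an absolute constant $\nu_0$, iterate $x\leftarrow x-P^{-1}\nabla f(x)$ from $\tilde x_0$.
3. Otherwise, set $\pi_i\propto u_i+1/n$, $t_{\max}=\lceil\log_2\nu\rceil$ and $m=\lceil n/t_{\max}\rceil$. In stage $s$, compute $\nabla f(\tilde x_s)$, set $x_0=\tilde x_s$, and take $t_{\max}$ steps

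$$x_{t+1}=x_t-P^{-1}\Big(\nabla f(\tilde x_s)+\frac1m\sum_{l=1}^m\frac{\nabla\psi_{I_l}(x_t)-\nabla\psi_{I_l}(\tilde x_s)}{n\pi_{I_l}}\Big)$$

with fresh independent $I_l\sim\pi$. The last iterate is $\tilde x_{s+1}$.

**Theorem 5 (Convergence rate).** *Suppose Assumption 1 holds, $r$ is admissible, and $\tilde x_0\in U(r/3)$. For every $\epsilon\in(0,\frac12)$, with probability at least $0.9$, Algorithm 2 reaches relative error $\epsilon$ within the query and round bounds of Theorem 1.*

The proof, in Appendix B, follows [8] in separating an exact preconditioned step from the gradient noise. The scores make the variance depend on $\sum_iu_i$ in place of $\kappa$. The step size is one, and the mini-batch size is essentially the one used in the experiments of [8].

## 5 Globally convergent algorithm

Far from the optimum, the cost depends on how much the Hessian changes. It still does not depend on the conditioning.

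**Theorem 6.** *Suppose Assumption 1 holds, and let $\Delta=f(x_0)-f(x^*)$. Each of the following is achieved with probability at least $0.9$.*

*(a) If $f$ is self-concordant and $\Delta$ is replaced by a known upper bound, absolute error $\epsilon<\frac12$ is reached with $O\big((nL+dL^4)(\Delta+\log(1/\epsilon))\big)$ queries.*

*(b) If $\nabla^2\psi_i(x)\preceq\chi\nabla^2\psi_i(y)$ for all $i,x,y$ and a known $\chi$, relative error $\epsilon<\frac12$ is reached with $O\big(nL+dL^4+(n+\chi^2d)\log(1/\epsilon)\big)$ queries.*

Part (a) is a damped Newton method that calls Algorithm 1 at each step. Part (b) calls it once and then runs SVRG. Both proofs are in Appendix B.

## 6 Conclusions

The query cost of second-order information in a convex finite sum is additive in $n$ and $d$, up to logarithms. As a result, SVRN needs neither a supplied Hessian estimate nor the assumption $n\gg\kappa$, and for quadratics its rate with $d$ in place of $\kappa$ is optimal over the range described after Theorem 3. For non-quadratic components we use Hessian-vector products, and our sharp rate is local. We have not analyzed finite differences or rounding errors, and we have not optimized the logarithmic factor multiplying $d$.

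## A Proofs for the Hessian approximation

### A.1 Preliminaries

We use the following published results.

**Lemma 1.**

*(a) (From [16].) There is $c_0\in(0,1/11]$ with the following property. If $0\preceq\Sigma\preceq I$, $\operatorname{tr}\Sigma\le c_0k$ and $k\ge1/c_0$, then the empirical second moment $\hat\Sigma$ of $k$ independent $N(0,\Sigma)$ vectors satisfies $\|\hat\Sigma-\Sigma\|\le\frac12$ with probability at least $1-e^{-c_0k}$.*

*(b) (Matrix Bernstein [27].) If $Z_i$ are independent, centered, symmetric $d\times d$ matrices with $\|Z_i\|\le b$ and $\|\sum_i\mathbb EZ_i^2\|\le\sigma^2$, then $\Pr\{\|\sum_iZ_i\|\ge\eta\}\le2d\exp\big(-\frac{\eta^2/2}{\sigma^2+b\eta/3}\big)$.*

*(c) ([13, Proposition 10.4].) If $\Gamma$ is a $(k+p)\times k$ standard Gaussian matrix with $k\ge2$ and $p\ge4$, then $\Pr\big\{\sigma_{\min}(\Gamma)\le\frac{p+1}{et\sqrt{k+p}}\big\}\le t^{-(p+1)}$ for $t\ge1$.*

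*(d) ([12].) If $\Gamma$ is an $m\times m$ standard Gaussian matrix, then $\Pr\{\|\Gamma\|>2\sqrt m+u\}\le e^{-u^2/2}$.*

For $E\succeq0$, let $d_\lambda(E)=\operatorname{tr}(E(E+\lambda I)^{-1})$. This is increasing in $E$ and is at most $\operatorname{tr}E/\lambda$. Comparing eigenvalues gives

$$\min\{1,\operatorname{tr}E\}\le2d_1(E),\qquad\text{and}\qquad \operatorname{tr}E\le2d_1(E)\ \text{ if }\|E\|\le1.\tag{2}$$

The next two lemmas are standard. In both, $E\succeq0$ is fixed and $\Omega$ is a $d\times k$ standard Gaussian matrix.

**Lemma 2.** *Let $D=E\Omega(\Omega^\top E\Omega)^\dagger\Omega^\top E$. Then $0\preceq D\preceq E$, and $D=E$ almost surely if $k\ge d$. If $k\ge1/c_0$ and $d_\lambda(E)\le c_0k$, then $\|E-D\|\le\lambda$ with probability at least $1-e^{-c_0k}$.*

*Proof.* We have $D=E^{1/2}\Pi E^{1/2}$, where $\Pi$ projects onto the range of $E^{1/2}\Omega$. This gives the first two claims. It also shows that $\|E-D\|=\|(I-\Pi)E(I-\Pi)\|$. So it suffices to bound $u^\top Eu$ over unit vectors $u$ with $\Omega^\top E^{1/2}u=0$.

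Apply Lemma 1(a) to $\Sigma=E(E+\lambda I)^{-1}$, using the columns of $\Sigma^{1/2}\Omega$ as samples. For $w=(E+\lambda I)^{1/2}u$ we have $w^\top\hat\Sigma w=0$. Therefore

$$u^\top Eu=w^\top\Sigma w\le\tfrac12\|w\|^2=\tfrac12(u^\top Eu+\lambda),$$

which gives $u^\top Eu\le\lambda$. ∎

**Lemma 3.** *Let $t=\operatorname{tr}(\Omega^\top E\Omega)/k$. Then $\mathbb Et=\operatorname{tr}E$. Moreover, $(se^{1-s})^{k/2}$ bounds $\Pr\{t<s\operatorname{tr}E\}$ for $0<s<1$, and bounds $\Pr\{t>s\operatorname{tr}E\}$ for $s>1$.*

*Proof.* We may assume $\operatorname{tr}E=1$. Let $w_l$ be the eigenvalues of $E$. For $z<1$, concavity of $w\mapsto\ln(1-zw)$ gives

$$\mathbb Ee^{zkt/2}=\prod_l(1-zw_l)^{-k/2}\le(1-z)^{-k/2}.$$

Apply Markov's inequality with $z=1-1/s$. ∎

For $s=\frac12$ and $s=2$, the bound is at most $e^{-k/11}\le e^{-c_0k}$.

### A.2 One call to Refine

**Lemma 4.** *Fix $S$ and $P$ with $0\prec P\preceq2(H_S+R)$. Let $\phi_i=\operatorname{tr}(H_i(H_i+P)^{-1})$. There is an event $\mathcal G$ of probability at least $1-\frac{|S|}{200n}-\frac1{100n}$ on which:*

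- *the output $P'$ of* Refine$(S,P,\eta)$ *satisfies $P'\approx_\eta H_S+R$;*
- *$H_i\preceq u_i(H_S+R)$ for all $i\in S$.*

*If $M$ is the number of products made after screening, then*

$$\mathbb E[M\mathbf 1_{\mathcal G}]\le C\theta L^3\eta^{-2}\sum_{i\in S}\phi_i,\qquad \mathbb E\sum_{i\in S}u_i\le4\theta\sum_{i\in S}\phi_i.$$

*Proof.* For the analysis, define $D_j,E_j,t_j,p_j$ for every component and all $j\le J$, whether or not the algorithm reaches them. They depend on the Gaussian matrices but not on the $U_i$. We have

$$A_i=E_0\succeq E_1\succeq\dots\succeq E_J=0,\qquad d_1(E_j)\le d_1(A_i)=\phi_i.$$

*Good probes.* For each $i\in S$, require that $\operatorname{tr}E_0\le\theta t_0$, and that for $1\le j\le J$,

$$\tfrac12\operatorname{tr}E_{j-1}\le t_j\le2\operatorname{tr}E_{j-1},\qquad \|E_j\|\le\frac{\operatorname{tr}E_{j-1}}{c_0k_j},\qquad \|E_j\|\le1\ \text{ if }\phi_i\le c_0k_j.\tag{3}$$

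By Lemma 3, the first requirement fails with probability at most $(e/\theta)^{q/2}=1/(400n)$. Since $\Omega_j$ is independent of $E_{j-1}$, Lemmas 2 and 3 show that (3) fails with probability at most $4Je^{-c_0k_1}\le1/(400n)$. So the probes are good except with probability $|S|/(200n)$. Condition on good probes.

*Accuracy.* We have $\|E_0\|\le\theta t_0$ and $\|E_j\|\le2t_j/(c_0k_j)$. The residuals decrease, so the definition of $p_j$ gives

$$p_j\ge\min\{1,K\|E_{j-1}\|\}\ge\min\{1,K\|D_j\|\}.\tag{4}$$

In particular, $p_j=0$ implies $D_j=0$. Averaging over $U_i$ therefore gives $\mathbb EX_i=\sum_jD_j=A_i$.

Let $B=(H_S+R)^{-1/2}P^{1/2}$, so that $\|B\|^2\le2$. Terms of $X_i$ with $p_j=1$ are not random. Collect the other terms in

$$Y_i=\sum_{j:\,0<p_j<1}\frac{\mathbf 1\{U_i<p_j\}}{p_j}\,BD_jB^\top.$$

These matrices are independent, and $0\preceq Y_i\preceq(2J/K)I$ by (4). Also $\sum_i\mathbb EY_i\preceq\sum_iBA_iB^\top\preceq I$. Thus Lemma 1(b) applies to $Y_i-\mathbb EY_i$ with $b=\sigma^2=2J/K$. It gives

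$$\Big\|B\sum_{i\in S}(X_i-A_i)B^\top\Big\|\le\eta,$$

except with probability $2de^{-\eta^2K/(6J)}=2de^{-4L}\le1/(100n)$. This inequality says that $P'\approx_\eta H_S+R$. Let $\mathcal G$ be the event that it holds and the probes are good.

*Scores.* On $\mathcal G$, the norm of $BA_iB^\top=(H_S+R)^{-1/2}H_i(H_S+R)^{-1/2}$ is at most $1$ and at most $2\theta t_0$. Hence it is at most $u_i$. Without any conditioning, Jensen's inequality and (2) give

$$\mathbb Eu_i\le2\theta\min\{1,\operatorname{tr}A_i\}\le4\theta\phi_i,\qquad \mathbb Ep_1\le2K\theta\phi_i.$$

*Cost.* Given the probes, component $i$ uses $\sum_{j\le J}k_jp_j$ products after screening, in expectation. Let $j^*$ be the least $j\ge1$ with $c_0k_j\ge\phi_i$. Then $k_{j^*}\le k_1+2\phi_i/c_0$. The stages $j\le j^*+1$ contribute at most

$$4k_{j^*}p_1\le4k_1p_1+8\phi_i/c_0.$$

For $j^*+2\le j\le J$ and good probes, (3) gives $\|E_{j-2}\|\le1$. So $\operatorname{tr}E_{j-2}\le2\phi_i$ by (2), and

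$$k_jp_j\le\frac{4Kt_{j-1}}{c_0}\le\frac{8K\operatorname{tr}E_{j-2}}{c_0}\le\frac{16K\phi_i}{c_0}.$$

Summing and taking expectations bounds the contribution of $i$ to $\mathbb E[M\mathbf 1_{\mathcal G}]$ by $CK(\theta k_1+J)\phi_i$. Since $J,k_1=O(L)$, this is at most $C\theta L^3\phi_i/\eta^2$. ∎

### A.3 Proof of Theorem 4

Each call takes at most $J+1$ rounds and returns a matrix that is at least $R$. Screening uses $q\sum_r|S_r|\le2qn$ products in total.

Suppose that

$$P_{r+1}\approx_{1/2}H_{S_{r+1}}+R.\tag{5}$$

This holds initially, because $S_{\ell+1}$ is empty. It implies the hypothesis of Lemma 4 for call $r$. The event $\mathcal G$ of that call then gives (5) for the next call. There are at most $n$ calls, so they all succeed except with probability $0.02$. In that case (a) and the first part of (b) hold.

Under (5), the quantities $\phi_i$ of call $r$ satisfy

$$\sum_{i\in S_r}\phi_i\le2Z_r,\qquad Z_r=\sum_{i\in S_r}\operatorname{tr}\big(H_i(H_i+H_{S_{r+1}}+R)^{-1}\big).$$

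The variable $Z_r$ depends only on the random ordering. We bound its mean as in [6]. Every set $T$ satisfies

$$\sum_{i\in T}\operatorname{tr}\big(H_i(H_T+R)^{-1}\big)=\operatorname{tr}\big(H_T(H_T+R)^{-1}\big)\le d_R.$$

So the terms of $Z_r$ with $i\in S_{r+1}$ sum to at most $d_R$. At most $|S_{r+1}|+1$ terms remain. By exchangeability within $T=S_{r+1}\cup\{i\}$, each has mean at most $d_R/(|S_{r+1}|+1)$. Hence $\mathbb EZ_r\le2d_R$.

Now let $\mathcal E$ be the event that all calls succeed, and let $M_{\rm tot}$ count all products made after screening. Lemma 4 gives

$$\mathbb E[M_{\rm tot}\mathbf 1_{\mathcal E}]\le C\theta d_RL^3(\ell+\eta^{-2}),\qquad \mathbb E\Big[\mathbf 1_{\mathcal E}\sum_iu_i\Big]\le16\theta d_R.$$

Applying Markov's inequality to each, with failure probability $0.01$, proves (c) and the rest of (b). ∎

## B Proofs for the convergence analysis

### B.1 Proof of Theorem 5

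**Setup cost.** Our choice of $q$ gives $\theta\le e(2+\nu)^{1/4}$ and $q=O(1+\log d/\log(2+\nu))$. By Young's inequality,

$$\theta dL^4\le C(d+n^{1/4}d^{3/4})L^4\le C(n+dL^6)\le C\big(n+d\log^6(2d)\big).$$

For the last step, consider $n\le d^2$ and $n>d^2$ separately. So Algorithm 1 fits within the claimed bounds.

Condition on its success, and write $H=\nabla^2f(\tilde x_0)$. Then

$$0.99H\preceq P\preceq1.0201H,\qquad H_i\preceq1.01u_iH,\qquad \sigma:=\sum_i(u_i+1/n)\le C\theta d.$$

**The exact step.** For $x\in U(r)$ we have $\nabla f(x)=\bar H(x-x^*)$, where $\bar H\approx_{0.01}H$ is the average Hessian on the segment from $x^*$ to $x$. Therefore

$$\|x-P^{-1}\nabla f(x)-x^*\|_H=\|P^{-1}(P-\bar H)(x-x^*)\|_H\le0.1\,\|x-x^*\|_H.\tag{6}$$

Taylor's theorem also gives $f(x)-f(x^*)\approx_{0.01}\frac12\|x-x^*\|_H^2$ on $U(r)$. These two facts settle the case $\nu<\nu_0$.

**The noise.** Suppose $x_t,\tilde x_s\in U(r)$, and put $\delta=x_t-\tilde x_s$. Let $M_i$ be the average of $\frac1n\nabla^2\psi_i$ on the segment between them. Then $\frac1n(\nabla\psi_i(x_t)-\nabla\psi_i(\tilde x_s))=M_i\delta$. Admissibility gives

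$$0\preceq M_i\preceq2H_i+H/n\preceq3\sigma\pi_iH,\qquad \sum_iM_i\preceq1.01H.$$

It follows that $M_iH^{-1}M_i\preceq3\sigma\pi_iM_i$. The error $\zeta$ of the gradient estimate has mean zero, and

$$\mathbb E\|\zeta\|_{H^{-1}}^2\le\frac1m\sum_i\frac{\delta^\top M_iH^{-1}M_i\delta}{\pi_i}\le\frac{3.03\,\sigma}{m}\|\delta\|_H^2.$$

Write $e_t=\|x_t-x^*\|_H$, $\tilde e_s=\|\tilde x_s-x^*\|_H$ and $\rho=7\sigma/m$. Combining the last bound with (6), the conditional expectation of the next squared error satisfies

$$\mathbb Ee_{t+1}^2\le(0.01+\rho)e_t^2+\rho\,\tilde e_s^2.\tag{7}$$

We have $\rho\le C\nu^{-3/4}\log\nu$. Choose $\nu_0\ge100$ large enough that $\rho\le\frac14\nu^{-1/2}$ and $\rho t_{\max}\le0.01$ for all $\nu\ge\nu_0$.

**Staying in the neighborhood.** If an iterate leaves $U(r)$, keep its error but redefine all later errors to be zero. Then (7) always holds. Within a stage, it gives $\mathbb Ee_t^2\le(50^{-t}+2\rho)\,\mathbb E\tilde e_s^2$. Hence

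$$\mathbb E\tilde e_{s+1}^2\le\nu^{-1/2}\,\mathbb E\tilde e_s^2,\qquad \sum_{t=1}^{t_{\max}}\mathbb Ee_t^2\le0.041\,\mathbb E\tilde e_s^2.$$

The expected sum of the squared errors of all new iterates, over all stages, is thus at most $0.05\,\tilde e_0^2$. An iterate outside $U(r)$ has squared error at least $8\tilde e_0^2$, because $\tilde x_0\in U(r/3)$. So no iterate leaves, except with probability $0.01$.

By Markov's inequality, the relative error after $s$ stages is at most $103\,\nu^{-s/2}$, except with a further probability $0.01$. Take $s=\lceil2\ln(103/\epsilon)/\ln\nu\rceil$. Each stage uses at most $5n$ queries and $t_{\max}+1$ rounds, which gives the claimed bounds. The total failure probability is at most $0.07$. ∎

### B.2 Proof of Theorem 6

In both parts we use Algorithm 1 with $R=\mu I/100$, $\eta=0.01$ and $q=\lceil L\rceil$. A call costs $O(nL+dL^4)$ queries. If it is aborted, we set $P=I$.

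**(a)** We use two standard facts about self-concordant functions [4, 22]. Let $g=\nabla f(x)$, $H=\nabla^2f(x)$ and $\lambda=\|g\|_{H^{-1}}$.

- If $\|h\|_H<1$, then $f(x+h)\le f(x)+g^\top h-\|h\|_H-\ln(1-\|h\|_H)$.
- If $\lambda\le0.68$, then $f(x)-f(x^*)\le\lambda^2$.

At an iterate $x$ with $g\ne0$, compute $P$ and set $v=P^{-1}g$. One pass of products gives $\|v\|_H$. Let $\hat\lambda=g^\top v/\|v\|_H$, and take the step

$$h=-\frac{\hat\lambda}{1+\hat\lambda}\cdot\frac v{\|v\|_H}.$$

By the first fact, $f$ decreases by at least $\hat\lambda-\ln(1+\hat\lambda)\ge0$, whether or not the call succeeded.

If it succeeded, then $\hat\lambda^2\ge0.99\,g^\top P^{-1}g\ge0.97\lambda^2$. By the second fact, the decrease is then $\Omega(\min\{1,f(x)-f(x^*)\})$. So $T=O(\Delta+\log(1/\epsilon))$ successful steps suffice. Among $2T$ steps, the expected number of failed calls is at most $0.1T$. Markov's inequality finishes the proof.

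**(b)** Compute $P$ and the scores at $x_0$, and suppose the call succeeds. In the coordinates $P^{1/2}x$, component $i$ is $L_i$-smooth for $L_i=2\chi n(u_i+1/n)$, and $f$ is $1/(2\chi)$-strongly convex. The average of the $L_i$ is $\bar L=O(\chi d)$.

For convex $L_i$-smooth components with a $\mu'$-strongly convex average, SVRG with sampling proportional to $L_i$ reaches expected relative error $\epsilon'$ in $O((n+\bar L/\mu')\log(1/\epsilon'))$ gradient queries [29]. Take $\epsilon'=\epsilon/20$ and apply Markov's inequality. ∎

## C Proof of Theorem 3

Throughout, let $\nu=N/d$. By taking $C$ large, we may assume that $\nu$ and $N/n$ exceed any fixed constant.

### C.1 Upper bound

Query every component at the origin. After that, each product costs one gradient query. Run Algorithm 1 on $H_i=\frac1n\nabla^2\psi_i$ with

$$\eta=\nu^{-1/8},\qquad R=\eta\mu I,\qquad q=\lceil8\ln(400n)/\ln\nu\rceil.$$

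Then $\theta\le e\nu^{1/4}$, so the algorithm needs at most $2qn+O(NL^4/\sqrt\nu)$ products.

Since $n\le d\nu$, we have $q\le17+8\ln d/\ln\nu$. The hypotheses $N\ge Cn$ and $(N/n)\ln\nu\ge C\ln d$ therefore give $2qn\le N/8$. The hypothesis $N\ge C(n+d\ln^8d)$ makes $\nu/L^8$ as large a constant as we wish, as one sees by considering $n\le d^2$ and $n>d^2$. So the setup uses at most $N/2$ queries.

With probability $0.95$ we have $(1-\eta)H\preceq P\preceq(1+\eta)^2H$. Each step $x\leftarrow x-P^{-1}\nabla f(x)$ then multiplies the excess loss by at most $4\eta^2\le\nu^{-1/8}$. The remaining budget pays for at least $N/(4n)$ steps. ∎

### C.2 Lower bound

Call $G=(\Gamma+\Gamma^\top)/\sqrt{2m}$ a *GOE matrix* if $\Gamma$ is an $m\times m$ standard Gaussian matrix. The following lemma shows that one incompletely queried component keeps the solution away from any known small subspace.

**Lemma 5.** *Let $m=100T$ for an integer $T\ge1$. Fix a matrix $M$, a vector $b$, a subspace $V\subseteq\mathbb R^m$ of dimension at most $8T$, and an orthogonal projector $Q$ of rank at least $m-8T$. Let $G$ be a GOE matrix, $\gamma>0$ and $t\ge1$. With probability at least $1-t^{-67T}$,*

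$$\|(M+\gamma QGQ)v-b\|\ge\frac{\gamma}{4t}\|Qv\|\qquad\text{for all }v\in V.$$

*Proof.* Inside the range of $Q$, choose a subspace $Y\supseteq QV$ of dimension $8T$. Also inside that range, choose a subspace $W$ of dimension $75T$ orthogonal to $Y$, $QMV$ and $Qb$. This is possible because $92T-8T-8T-1\ge75T$.

The projection of $(M+\gamma QGQ)v-b$ onto $W$ equals the projection of $\gamma GQv$. Since $W\perp Y$, the block of $G$ that maps $Y$ to $W$ has independent $N(0,1/m)$ entries. By Lemma 1(c), except with probability $t^{-67T}$, its least singular value is at least

$$\frac{67T}{et\sqrt{75T}\sqrt{100T}}\ge\frac1{4t}.\qquad∎$$

**The instance.** Set

$$T=\lceil N/n\rceil,\qquad m=100T,\qquad B=\lfloor d/m\rfloor,\qquad h=\lfloor n/B\rfloor,\qquad \beta=\frac1{6+2\sqrt{\ln(100n)}}.$$

The hypotheses give $B\ge1$, $100\le h\le400\nu$ and $n\le2Bh$.

Form $B$ disjoint blocks of $m$ coordinates, and assign $h$ components to each block. For a component $i$ assigned to block $a$, let

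$$\psi_i(x)=\tfrac12x_a^\top(I+\beta G_i)x_a-b^\top x_a,$$

where $b$ is a fixed unit vector and the $G_i$ are independent GOE matrices. Unassigned components are zero. Finally, add $\frac h{2n}\|x_{\rm rest}\|^2$ to every component, where $x_{\rm rest}$ holds the unused coordinates. The starting point is $0$.

Block $a$ of the minimizer solves $\bar H_ax_a^*=b$, where $\bar H_a=I+\frac\beta h\sum_iG_i$ and the sum runs over its components.

Call the instance *valid* if $\|\beta G_i\|\le\frac12$ for all $i$. By Lemma 1(d), this has probability at least $0.99$. A valid instance has convex components and satisfies $\frac12I\preceq\bar H_a\preceq\frac32I$. It meets Assumption 1 with $\mu=h/(2n)$. On invalid instances we let the algorithm behave arbitrarily, within its query budget.

**Conditioning.** Fix the algorithm's random seed. A query to component $i$ reveals one product $G_iv$. Let $V_i$ be the span of the vectors queried at $i$ so far, and let $Q_i$ project onto $V_i^\perp$.

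At any stopping time, the history determines $G_i-Q_iG_iQ_i$. Given the history, the matrices $Q_iG_iQ_i$ are independent, and each is distributed as it would be for a fresh GOE matrix. This follows by induction from rotation invariance: for a unit vector $v$ in the range of a projector $Q$, the vector $QGv$ is independent of $(Q-vv^\top)G(Q-vv^\top)$.

**One block.** Fix a block $a$. Follow the algorithm until it halts or is about to make its $(4Th+1)$-st query to this block. Divide its queries to the block into $17T$ consecutive epochs of at most $\lfloor h/4\rfloor$ queries each. The last epochs may be empty.

Call a component of the block *light* if it has received at most $8T$ queries so far. At all times, more than $h/2$ components are light. At the end of epoch $e$, define

$$\delta_e=\min_{j\text{ light}}\operatorname{dist}(x_a^*,V_j).$$

On a valid instance, $\delta_0=\|x_a^*\|\ge\frac23$.

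At the end of epoch $e$, let $i$ be the first light component that was not queried during the epoch. Such a component exists, and $\|Q_ix_a^*\|\ge\delta_{e-1}$.

Condition on the history and on all matrices other than $G_i$. Then $\bar H_a=M+\frac\beta hQ_iG_iQ_i$ for a fixed $M$. Apply Lemma 5 with $t=h$ to $V=V_j$, for every light $j$. When the instance is valid and the conclusion of the lemma holds, every $v\in V_j$ satisfies

$$\tfrac32\|v-x_a^*\|\ge\|\bar H_av-b\|\ge\frac\beta{4h^2}\|Q_iv\|\ge\frac\beta{4h^2}\big(\|Q_ix_a^*\|-\|v-x_a^*\|\big).$$

Hence $\delta_e\ge\xi\,\delta_{e-1}$, where $\xi=\beta/(7h^2)$.

If the algorithm halts within the query limit of this block, apply the same argument once more. This time let $V$ be the span of block $a$ of its output $\hat x$, and let $i$ be the first light component. We obtain

$$\|\hat x_a-x_a^*\|\ge\tfrac23\,\xi^{18T}.\tag{8}$$

We have used Lemma 5 at most $18Th$ times. So all of its conclusions hold for this block, except with probability $18Th^{1-67T}\le10^{-3}$.

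**All blocks.** By Markov's inequality, with probability at least $0.996$, a conclusion of Lemma 5 fails in fewer than $B/4$ blocks. Also, fewer than $N/(4Th)\le B/2$ blocks receive more than $4Th$ queries. So with probability at least $0.98$, the instance is valid and (8) holds in at least $B/4$ blocks. In that case

$$f(\hat x)-f(x^*)\ge\frac B4\cdot\frac hn\cdot\frac{\xi^{36T}}9,\qquad f(0)-f(x^*)\le\frac{Bh}n.$$

The relative error is therefore at least $\xi^{36T}/36$.

Finally, $T\le2N/n$, $h\le400\nu$ and $\ln n\le\ln d+\ln\nu\le2\nu$. So this error exceeds $\nu^{-CN/n}$ for an absolute constant $C$. Averaging over the seed and the instance shows that some fixed valid instance forces this error with probability at least $0.98$. ∎
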